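\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sharp arithmetic phase transition on $\Z^d$]{Sharp Arithmetic Phase Transition for Quasi-Periodic Long-Range Operators on $\ell^2(\Z^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

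\begin{abstract}
We prove a sharp arithmetic transition in the phase for long-range operators on $\ell^2(\Z^d)$ with cosine potential and Diophantine frequency, in every dimension. For almost every small hopping of prescribed exponential decay, and for explicit hoppings of stretched exponential decay, the operator is localized when the phase resonances are weaker than the decay of the hopping, and has purely singular continuous spectrum when they are stronger. For every small smooth hopping symbol, including the Almost Mathieu Operator on $\Z^d$ at large coupling, the convergence of a series over the spectral gaps determines the eigenvalues at all phases that are not completely resonant.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the dependence on the phase $\theta\in\T=\R/\Z$ of the spectral type of
\begin{equation}\label{L}
(L_{V,\theta}u)(n)=\sum_{k\in\Z^d}\widehat V_k\,u(n-k)+2\cos2\pi(\theta+n\cdot\alpha)\,u(n),\qquad n\in\Z^d .
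\end{equation}
The hopping amplitudes $\widehat V_k$ are the Fourier coefficients of a real function $V$ on $\T^d$. The choice $V=2\lambda^{-1}\sum_l\cos2\pi x_l$ gives $\lambda^{-1}$ times the Almost Mathieu Operator (AMO) on $\Z^d$,
\begin{equation}\label{amo}
\Delta+2\lambda\cos2\pi(\theta+n\cdot\alpha).
\end{equation}
The Aubry dual of \eqref{L} is the multi-frequency Schr\"odinger operator on $\ell^2(\Z)$ with potential $V(x+n\alpha)$. We write $\rho(E)\in[0,1/2]$ for its rotation number.

Let $|n|=\sum_l|n_l|$ and $\|t\|_\T=\dist(t,\Z)$. Throughout, $d\geq1$ is arbitrary and $\alpha\in\R^d$ is Diophantine: for some $\kappa\in(0,1)$ and $\tau>d$,
\begin{equation}\label{DC}
\|n\cdot\alpha\|_\T\geq\kappa|n|^{-\tau},\qquad n\in\Z^d\setminus\{0\}.
\end{equation}
The set of \emph{completely resonant} phases is $\Lambda=\{\theta:2\theta\in\alpha\cdot\Z^d+\Z\}$.

\subsection{Sharp transition in the phase}
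When $\|2\theta-n\cdot\alpha\|_\T$ is very small, the potential in \eqref{L} is almost symmetric under a reflection of the lattice. Jitomirskaya and Simon \cite{JS} showed that in one dimension such near symmetries exclude eigenvalues for a dense $G_\delta$ set of phases. Their strength is measured by
\[
\delta(\theta)=\limsup_{|n|\to\infty}\frac{-\ln\|2\theta-n\cdot\alpha\|_\T}{|n|}.
\]
For \eqref{amo} with $d=1$ and $\lambda>1$, Jitomirskaya \cite{J} proved localization at non-resonant phases. Jitomirskaya and Liu \cite{JL} then found the sharp transition: there is localization for $\delta(\theta)<\ln\lambda$ and purely singular continuous spectrum for $\delta(\theta)>\ln\lambda$. The transition for the one-dimensional AMO is now known for all irrational frequencies \cite{JL2,Cum}. In \cite{JS,JL}, eigenvalues are excluded by means of the Wronskian of a solution and its reflection. That argument needs nearest-neighbor hopping on $\Z$.

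For $d\geq2$, progress has been on the localization side, beginning with \cite{CD}. Using reducibility of the dual cocycle, an approach also developed in \cite{AYZ}, Jitomirskaya and Kachkovskiy \cite{JK} obtained pure point spectrum for small analytic $V$ and almost every phase. Ge and You \cite{GY} reached every Diophantine phase, and Cai, Lv, Shan and Wang \cite{CLSW} did so for finitely smooth $V$. The closest result to ours is due to Ge, You and Zhou \cite{GYZ}. If $V$ is analytic in a strip of width $r$ and $\delta(\theta)<2\pi r$, they prove localization once the coupling exceeds a bound that depends on $\delta(\theta)$. Their condition is optimal in the sense that it is sharp for the one-dimensional AMO. To our knowledge, no sharp threshold in $\theta$ was known for a fixed operator \eqref{L} with genuinely multidimensional hopping.

\begin{definition}
A \emph{length} is an even subadditive function $h:\Z^d\to[0,\infty)$ with $h(0)=0$; we allow $h\equiv0$. Put
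\[
\|V\|_{h,p}=\sum_{k}|\widehat V_k|\,e^{h(k)}(1+|k|)^p .
\]
A length is \emph{standard} if $h(n)=|n|_*^\beta$ for a norm $|\cdot|_*$ on $\R^d$ and some $0<\beta\leq1$. In that case let
\[
\delta_h(\theta)=\limsup_{|n|\to\infty}\frac{-\ln\|2\theta-n\cdot\alpha\|_\T}{h(n)} .
\]
\end{definition}

Note that $\delta_h=0$ on $\Lambda$, and that $\delta_h(\pm\theta+m\cdot\alpha)=\delta_h(\theta)$ for $m\in\Z^d$.

Below, $s_0=40000(\tau+1)$, and $\varepsilon_*=\varepsilon_*(\kappa,\tau,d)>0$ is the constant of Theorem~\ref{structure}. Fix a standard length $h$, an exponent $s\geq s_0+d+1$, and $\varepsilon>0$ with $\varepsilon\sum_n(1+|n|)^{-d-1}\leq\varepsilon_*$. Set
\[
f(n)=(1+|n|)^{-s}e^{-h(n)},\qquad \Omega=\{V\text{ real}:\ |\widehat V_n|\leq\varepsilon f(n)\text{ for all }n\}.
\]
Let $\mathbb P$ be the probability measure on $\Omega$ under which each $\widehat V_n$ is uniform in its disc (in its interval for $n=0$), independently apart from the relation $\widehat V_{-n}=\overline{\widehat V_n}$. Our main result places the transition at $\delta_h=1$.

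\begin{theorem}\label{main1}
Let $h(n)=|n|_*^\beta$ be a standard length.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Let $\|V\|_{h,s_0}\leq\varepsilon_*$, as is the case for all $V\in\Omega$. If $\delta_h(\theta)<1$, then $L_{V,\theta}$ has pure point spectrum, and every eigenfunction satisfies
\[
\limsup_{|n|\to\infty}\frac{\ln|u(n)|}{h(n)}\leq-(1-\delta_h(\theta)).
\]
\item For $\mathbb P$-almost every $V\in\Omega$, the operator $L_{V,\theta}$ has purely singular continuous spectrum for every $\theta$ with $\delta_h(\theta)>1$.
\item If $\beta<1$, the conclusion of \textup{(B)} holds for the explicit hopping $\widehat V_n=\varepsilon f(n)$.
\end{enumerate}
\end{theorem}

The null set in (B) does not depend on $\theta$. Neither does the smallness condition in (A); for $\beta=1$ this is the gain over \cite{GYZ} on the localization side. Both sides of the transition therefore occur for one and the same $V$.

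The next theorem needs no genericity. For $n\neq0$ let
\[
G_n=G_n(V)=\{E:\ 2\rho(E)=n\cdot\alpha \bmod\Z\}.
\]
This is the closure of the spectral gap with label $n$, or a point if that gap is collapsed. For $\theta\notin\Lambda$ let $E(\theta)$ be the unique energy with $\rho(E(\theta))=\|\theta\|_\T$.

\begin{theorem}\label{main2}
Let $\|V\|_{0,s_0}\leq\varepsilon_*$.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item For every $\theta\notin\Lambda$, the eigenvalues of $L_{V,\theta}$ are simple. They are exactly those energies $E=E(\theta+m\cdot\alpha)$, $m\in\Z^d$, for which
\begin{equation}\label{series}
\sum_{n\neq0}\frac{|G_n|^2}{\dist(E,G_n)^2}<\infty .
\end{equation}
\item For every $\theta\in\T$, the operator $L_{V,\theta}$ has no absolutely continuous spectrum.
\end{enumerate}
In particular, for $\theta\notin\Lambda$ the spectrum is purely singular continuous if and only if the series diverges at $E(\theta+m\cdot\alpha)$ for every $m$.
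\end{theorem}

Theorem~\ref{main1}(B) rests on the exact decay rate of the gaps.

\begin{theorem}\label{main3}
There is $R_0=R_0(\kappa,\tau,d)$ such that, for any length $h$ and $\|V\|_{h,s_0}\leq\varepsilon_*$, one has $|G_n|\leq e^{-h(n)}$ whenever $|n|\geq R_0$. If $h$ is standard, then for $\mathbb P$-almost every $V\in\Omega$,
\[
\lim_{|n|\to\infty}\frac{-\ln|G_n|}{h(n)}=1 .
\]
\end{theorem}

Exponential upper bounds for the gaps were proved in \cite{DG,LYZZ}, and the exact rate for the one-dimensional AMO in \cite{GYZ}.

For \eqref{amo}, put $\lambda_0=2^{s_0+1}d/\varepsilon_*$ and take $h(n)=|n|\ln(\lambda/\lambda_0)$. We obtain the following.

\begin{corollary}
Let $\lambda>\lambda_0$. Then Theorem~\ref{main2} applies to the AMO on $\Z^d$, and this operator has Anderson localization for all phases with $\delta(\theta)<\ln\lambda-\ln\lambda_0$.
\end{corollary}

\begin{remark}
For \eqref{amo} with $d\geq2$ we have no lower bound on $|G_n|$, so we do not convert \eqref{series} into a numerical threshold for that model. At $\delta_h(\theta)=1$, Theorem~\ref{main2} identifies the eigenvalues, but we do not claim that the eigenfunctions are complete.
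\end{remark}

\subsection{Novelty of the proof}
We use Eliasson's KAM scheme \cite{E}, feeding in the potential through successive approximations as in \cite{CCYZ,CLSW}. Keeping track of the structure of the conjugacies across infinitely many resonances is an idea of \cite{GYZ}, and KAM with subadditive Fourier weights appears in \cite{WY}. Our version measures every object in the frame of degree zero. A resonance then costs only a power of the scale, and no part of the weight $e^{h}$ is lost.

Up to a factor close to the identity, the conjugacy becomes a lacunary product of hyperbolic matrices of sizes $e^{t_i}$, one for each resonance. This is a matrix Riesz product, and its Fourier coefficients are explicit. We show that every $\ell^2$ eigenfunction must be a limit of its columns, so that eigenfunctions exist exactly when $\sum t_i^2<\infty$. This argument replaces the Wronskian.

A Moser--P\"oschel averaging step \cite{MP} identifies $\tanh2t_i$, up to a summable error, with the half-length of a gap divided by the distance from $E$ to its midpoint. Applied to perturbations of $V$, the same step gives lower bounds for gaps. For the explicit model, we compare $V$ with a truncation of $V$ which is small for a stronger weight.

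Completeness for almost every phase follows by averaging, as in \cite{JK}. To reach a prescribed phase we follow the homogeneity and uniformity scheme of \cite{GY,CLSW}, with compactness in place of continuity.

Section~2 fixes notation. Section~3 states the almost reducibility theorem and classifies the eigenfunctions. Section~4 treats localization, and Section~5 treats gaps and singular continuous spectrum. The almost reducibility theorem is proved in Section~6.

\section{Preliminaries}

Write $\ee(t)=e^{2\pi it}$, and let $e_+,e_-$ be the standard basis of $\mathbb C^2$. Unless stated otherwise, constants $C,c$ and implied constants depend only on $\kappa,\tau,d$.

\subsection{Cocycles and norms}
Conjugation by the unitary matrix $J=2^{-1/2}\left(\begin{smallmatrix}1&i\\1&-i\end{smallmatrix}\right)$ identifies $\mathrm{SL}(2,\R)$ with $\mathrm{SU}(1,1)$. It takes the rotation by $2\pi t$ to $D_t=\operatorname{diag}(\ee(t),\ee(-t))$. The Schr\"odinger cocycle becomes
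\[
\cS_E^V=J\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}J^{-1},
\]
and
\begin{equation}\label{shear}
\cS_{E+y}^{V+W}=\cS_E^V\,e^{(W-y)\cN},\qquad \cN=\frac i2\begin{pmatrix}1&1\\-1&-1\end{pmatrix}.
\end{equation}
We say that $B$ conjugates $\cS$ to $B(\cdot+\alpha)^{-1}\cS B$. For $n\in\Z^d$ and a constant matrix $A$, put
\[
Q_n(x)=D_{n\cdot x/2},\qquad A^{[n]}=Q_nAQ_n^{-1}.
\]
Thus $A^{[n]}$ is obtained by multiplying $A_{12}$ by $\ee(n\cdot x)$ and $A_{21}$ by $\ee(-n\cdot x)$.

For a matrix function, $\|F\|_{h,p}$ is the largest column sum of the norms of its entries. These are Banach algebra norms. If $B$ takes values in $\mathrm{SU}(1,1)$, then $\|B^{-1}\|_{h,p}=\|B\|_{h,p}\geq\sup_x\|B(x)\|$. For scalar functions we also have
\begin{equation}\label{tame}
\|\psi^2\|_{h,p}\leq2^{p+1}\|\psi\|_{h,0}\|\psi\|_{h,p}.
\end{equation}

\subsection{Rotation number}
We use the following standard facts \cite{JM,H,DS,E,HA}. The fibered rotation number $\rho(\cS)\in\T$ of a continuous cocycle homotopic to the identity depends continuously on $\cS$. It is unchanged by conjugacies homotopic to the identity, and conjugation by $Q_n$ subtracts $n\cdot\alpha/2$. For constant $A$ in a bounded set and $\cS$ close to $A$,
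\begin{equation}\label{holder}
\|\rho(\cS)-\rho(A)\|_\T\leq C\|\cS-A\|_\infty^{1/2}.
\end{equation}
The function $\rho(E)=\rho(\cS_E^V)$ is non-increasing from $1/2$ to $0$. It is locally constant exactly off the spectrum, and its values there lie in $\Lambda$.

A constant $A\in\mathrm{SU}(1,1)$ is elliptic if and only if $2\rho(A)\neq0$ in $\T$. In that case
\begin{equation}\label{diag}
A=PD_{\rho(A)}P^{-1},\quad P=\begin{pmatrix}\cosh t&z\\ \bar z&\cosh t\end{pmatrix},\quad |z|=\sinh t,\quad \sinh2t=\frac{|A_{12}|}{|\sin2\pi\rho(A)|}.
\end{equation}
Write $X(\mu,\nu)=\left(\begin{smallmatrix}i\mu&\nu\\ \bar\nu&-i\mu\end{smallmatrix}\right)$, so that $\|X(\mu,\nu)\|=|\mu|+|\nu|$. If $X(\mu,\nu)$ is small, then $A=\pm e^{X(\mu,\nu)}$ is elliptic exactly when $|\mu|>|\nu|$, and then
\begin{equation}\label{munu}
|\mu|=\pi\|2\rho(A)\|_\T\cosh2t,\qquad |\nu|=\pi\|2\rho(A)\|_\T\sinh2t .
\end{equation}

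\subsection{Aubry duality}
Let $u\in\ell^2(\Z^d)$ and $\psi=\sum_nu(n)\ee(n\cdot x)$. The equation $L_{V,\theta}u=Eu$ reads
\[
\ee(\theta)\psi(x+\alpha)+\ee(-\theta)\psi(x-\alpha)+V(x)\psi(x)=E\psi(x).
\]
Hence $u\mapsto\Psi=2^{-1/2}J(\psi,\ee(-\theta)\psi(\cdot-\alpha))^T$ is an isometry from the eigenspace onto the space of $L^2$ solutions of
\begin{equation}\label{bloch}
\cS_E^V(x)\Psi(x)=\ee(\theta)\Psi(x+\alpha).
\end{equation}
One recovers $\psi$ as the sum of the two components of $\Psi$. If $u$ is an eigenfunction at phase $\theta$, then $u(\cdot-m)$ is one at phase $\theta-m\cdot\alpha$, and $\overline{u(-\,\cdot)}$ is one at phase $-\theta$. The eigenvalue is the same in each case.

\begin{lemma}\label{mult}
Every eigenvalue of $L_{V,\theta}$ has multiplicity at most two. It is simple if $\theta\notin\Lambda$.
\end{lemma}

\begin{proof}
Let $\Psi,\Psi'$ be nonzero solutions of \eqref{bloch}. By ergodicity they are nonzero almost everywhere. The function $w=\det(\Psi,\Psi')\in L^1$ satisfies $w=\ee(2\theta)w(\cdot+\alpha)$. If $w=0$, then $\Psi'$ equals $\Psi$ times an invariant function, which is constant. Otherwise, a nonzero Fourier coefficient of $w$ shows that $\theta\in\Lambda$. In that case $w\neq0$ almost everywhere, and any third solution is a combination of $\Psi,\Psi'$ with invariant, hence constant, coefficients.
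\end{proof}

\section{Eigenfunctions of dual operators}

From now on
\[
b=\tau+1,\qquad a=100b,\qquad s_0=400a .
\]
The following theorem is proved in Section~\ref{KAM}.

\begin{theorem}\label{structure}
There are $N_0\geq10$ and $\varepsilon_*\in(0,1)$, depending only on $\kappa,\tau,d$, with the following property. Let $h$ be a length and $\|V\|_{h,s_0}\leq\varepsilon_*$. Then $\rho$ is $1/4$-H\"older on $[-3,3]$.

For each $E\in[-3,3]$ there is a finite or infinite sequence of sites $n_0=0,n_1,n_2,\dots$, with scales $N_0\leq K_1<K_2<\cdots$, for which \textup{(A)--(D)} hold. Here $\eta_i=\|2\rho(E)-n_i\cdot\alpha\|_\T$, and $K_{i+1}=\infty$ if $n_i$ is the last site.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item \textup{(Resonances)} One has $\eta_i\geq K_{i+1}^{-b}$ for $i\geq0$. For $i\geq1$,
\[
0<|n_i|\leq2K_i,\qquad \eta_i\leq2K_i^{-a},\qquad |n_{i+1}|\geq K_i^{99}\ \text{ if $n_{i+1}$ exists}.
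\]
If $|n_i|>N_0$, then $|n_i|\geq\frac12K_i^{2/3}$. Every $n$ with $|n|>N_0$ and $\|2\rho(E)-n\cdot\alpha\|_\T\leq|n|^{-2a}$ is one of the $n_i$.

\item \textup{(Normal forms)} There are $B_i:\T^d\to\mathrm{SU}(1,1)$, homotopic to the identity, and $A_i\in\mathrm{SU}(1,1)$ such that $B_iQ_{n_i}$ conjugates $\cS_E^V$ to $A_i+O(K_{i+1}^{-100a})$, and $\eta_i/2\leq\|2\rho(A_i)\|_\T\leq2\eta_i$. For $i\geq1$ one has $A_i=\pm e^{X_i}$, where $X_i=X(\mu_i,\nu_i)$ and
\[
|\mu_i|\leq CK_i^{-a},\qquad |\nu_i|\leq K_i^{-95a}e^{-h(n_i)} .
\]

\item \textup{(Product structure)} If $\eta_i>0$, let $P_i,t_i$ be given by \eqref{diag} for $A_i$, and put $\Pi_i=P_0^{[n_0]}\cdots P_i^{[n_i]}$, with $\Pi_{-1}=I$. Then $B_i=U_i\Pi_{i-1}$ with $\|U_i\|_{h,20a}\leq2$. The $U_i$ converge in this norm to some $U$; in the finite case $U$ is the last $U_i$. For $i\geq1$,
\[
\|\Pi_{i-1}\|_{h,p}\leq CK_i^{3b+p/2},\qquad 0\leq p\leq20a .
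\]

\item \textup{(Diagonal forms)} If $\eta_i>0$, then $U_i\Pi_i$ conjugates $\cS_E^V$ to $D_{\rho(E)}+O(K_{i+1}^{-50a})$.
\end{enumerate}
The error terms are uniform in $x$, and vanish when $K_{i+1}=\infty$.
\end{theorem}

In Sections 3--5 we assume $\|V\|_{h,s_0}\leq\varepsilon_*$. Then all eigenvalues and all $G_n$, $n\neq0$, lie in $[-3,3]$. By (A), for $i\geq1$,
\begin{equation}\label{lac}
K_{i+1}\geq K_i^{98},\qquad \sum_{l<i}|n_l|\leq\min\{|n_i|^{1/2},|n_i|/3\}.
\end{equation}
Put $\sigma_0=1$ and, for $i\geq1$ with $\eta_i>0$,
\[
\sigma_i=\frac{\sinh t_i}{\sqrt{\cosh2t_i}},\qquad \chi_i=\frac{\cosh t_i}{\sqrt{\cosh2t_i}} .
\]
Then $\sigma_i<\chi_i$ and $\sigma_i^2+\chi_i^2=1$. The conditions $\sum t_i^2<\infty$, $\sum\sigma_i^2<\infty$ and $\prod\chi_i>0$ are equivalent.

\begin{lemma}\label{riesz}
Let $v_i^\pm=\Pi_ie_\pm/\|\Pi_ie_\pm\|_{L^2}$. For $\mathcal I=\{l_1>l_2>\cdots\}\subset\{1,\dots,i\}$ put $k_{\mathcal I}=n_{l_1}-n_{l_2}+n_{l_3}-\cdots$. The points $k_{\mathcal I}$ are distinct, the Fourier coefficients of $v_i^\pm$ vanish outside $\{\mp k_{\mathcal I}\}$, and
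\[
\|\widehat{v_i^\pm}(\mp k_{\mathcal I})\|=\prod_{l\in\mathcal I}\sigma_l\prod_{l\in\{1,\dots,i\}\setminus\mathcal I}\chi_l .
\]
Moreover, $\langle v_i^+,v_{i'}^+\rangle=\prod_{i<l\leq i'}\chi_l$ for $i<i'$.
\end{lemma}

\begin{proof}
Expand $P_1^{[n_1]}\cdots P_i^{[n_i]}e_\pm$, and let $\mathcal I$ record the factors in which the off-diagonal entry is chosen. That term has frequency $\mp k_{\mathcal I}$. It is a multiple of $e_+$ or $e_-$ of modulus $\prod_{l\in\mathcal I}\sinh t_l\prod_{l\notin\mathcal I}\cosh t_l$. By \eqref{lac}, different sets give different frequencies. Since $\|P_0e_+\|=\|P_0e_-\|$, Parseval's identity gives the formula. For $\mathcal I\subset\{1,\dots,i\}$, the coefficient of $v_{i'}^+$ at $-k_{\mathcal I}$ is that of $v_i^+$ times $\prod_{i<l\leq i'}\chi_l$. This gives the last claim.
\end{proof}

\begin{theorem}\label{eig}
Let $\theta\notin\Lambda$.
\begin{enumerate}[label=\textup{(\Alph*)}]
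\item An energy $E\in[-3,3]$ is an eigenvalue of $L_{V,\theta}$ if and only if $E=E(\theta+m\cdot\alpha)$ for some $m$ and $\sum_it_i^2<\infty$.
\item Let $E=E(\theta)$, and replace each $n_i$ by $-n_i$ if $\theta=-\rho(E)$. Then
\begin{equation}\label{sigma}
\sigma_i\leq\min\Big\{1,\ \frac{C|n_i|^{-95a}e^{-h(n_i)}}{\|2\theta-n_i\cdot\alpha\|_\T}\Big\},\qquad i\geq1 .
\end{equation}
If $\sum\sigma_i^2<\infty$, the normalized eigenfunction $u^\theta$ with eigenvalue $E(\theta)$ satisfies
\begin{equation}\label{bumps}
|u^\theta(n)|\leq C\sum_{i\geq0}\sigma_i\max_{|k|\leq|n_i|^{1/2}}\frac{e^{-h(n+n_i+k)}}{(1+|n+n_i+k|)^{20a}} .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: Existence and decay.} By the symmetries in Section~2.3 we may assume $\theta=\rho(E)$. All $\eta_i$ are positive. Estimate \eqref{sigma} follows from $\sigma_i\leq\sinh2t_i$, \eqref{munu} and Theorem~\ref{structure}(B).

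Suppose $\sum t_i^2<\infty$. By Lemma~\ref{riesz}, $v_i^+$ converges in $L^2$ to a unit vector $v$; in the finite case let $v$ be the last term. By Theorem~\ref{structure}(C),(D) and $\|\Pi_ie_+\|_{L^2}\geq1$, the function $U_iv_i^+$ solves \eqref{bloch} up to an error $O(K_{i+1}^{3b-50a})$. Hence $\Psi=Uv$ solves \eqref{bloch}, and $\|\Psi\|_{L^2}\geq1/2$.

Group the Fourier coefficients of $v$ according to $i=\max\mathcal I$, with $i=0$ for $\mathcal I=\emptyset$. Those in the $i$-th group have norm at most $\sigma_i$, and by \eqref{lac} they lie within $|n_i|^{1/2}$ of $-n_i$. Convolving with $\widehat U$ and using $\|U\|_{h,20a}\leq2$ gives \eqref{bumps}.

It remains to prove necessity in (A). Let $\Psi$ solve \eqref{bloch} with $\|\Psi\|_{L^2}=1$.

\medskip
\textbf{Step 2: Finitely many resonances.} Let $n_i$ be the last site. The $2\Z^d$-periodic function $w=(B_iQ_{n_i})^{-1}\Psi$ satisfies $A_iw=\ee(\theta)w(\cdot+\alpha)$. So $\ee(\theta+k\cdot\alpha/2)$ is an eigenvalue of $A_i$ for some $k\in\Z^d$. It differs from $\pm1$ because $\theta\notin\Lambda$. Hence $A_i$ is elliptic, $\eta_i>0$, and $U_i\Pi_i$ conjugates $\cS_E^V$ exactly to $D_{\rho(E)}$. A nonzero Fourier coefficient of $(U_i\Pi_i)^{-1}\Psi$ now gives $\theta+m\cdot\alpha=\pm\rho(E)$.

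\medskip
\textbf{Step 3: Infinitely many resonances.} Let $i\to\infty$. Write $\rho=\rho(E)$, $K=K_{i+1}$, $R=K^{3/5}$, $H=U_i\Pi_i$ and $w=H^{-1}\Psi=(w_+,w_-)^T$. Then $\|w\|_{L^2}\leq CK^{3b}$, and Theorem~\ref{structure}(D) gives
\[
\sum_{k,\pm}|\ee(\theta+k\cdot\alpha)-\ee(\pm\rho)|^2\,|\widehat w_\pm(k)|^2\leq K^{-98a}.
\]
Call $(k,\pm)$ \emph{singular} if $\|\theta+k\cdot\alpha\mp\rho\|_\T<K^{-2a}$. The nonsingular coefficients of $w$ have total $\ell^2$ norm at most $K^{-47a}$.

There is at most one singular pair with $|k|\leq R$. Two pairs of equal sign would contradict \eqref{DC}. Two pairs of opposite sign would give $\|2\rho-k'\cdot\alpha\|_\T<2K^{-2a}$ with $|k'|\leq2R<|n_{i+1}|$. Since $\eta_{i+1}\leq2K^{-a}$, this would contradict \eqref{DC} for $n_{i+1}-k'$.

By Theorem~\ref{structure}(C) with $p=20a$, the Fourier coefficients of $H$ of order greater than $R/4$ have sum $O(K^{3b-2a})$. Their contribution to $\Psi=Hw$ is therefore $o(1)$ in $L^2$. If there were no singular pair with $|k|\leq R/2$, the modes $|k|\leq R/4$ of $\Psi$ would have norm $o(1)$. This is impossible for large $i$.

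Let $(m_i,\pm)$ be the singular pair, and put $\Phi_i=\widehat w_\pm(m_i)\ee(m_i\cdot x)\Pi_ie_\pm$. On the modes $|k|\leq3R/4$ we have $\Psi=U_i\Phi_i+o(1)$. On the remaining modes both sides are $o(1)$. Thus $\Phi_i\to\Phi:=U^{-1}\Psi\neq0$ in $L^2$. By Lemma~\ref{riesz},
\[
\max_k\|\widehat\Phi_i(k)\|=\|\widehat\Phi_i(m_i)\|=\|\Phi_i\|_{L^2}\prod_{l=1}^i\chi_l .
\]
The left side tends to $\max_k\|\widehat\Phi(k)\|>0$. Hence $\prod\chi_l>0$. Also $\|\widehat\Phi(m_i)\|$ stays away from zero, so the $m_i$ are bounded. Some pair $(m,\pm)$ is thus singular for infinitely many $i$, which means $\theta+m\cdot\alpha=\pm\rho$.
\end{proof}

\section{Arithmetic spectral localization}

In this section we prove Theorem~\ref{main1}(A). Whenever $u^{\theta+m\cdot\alpha}$ exists, put
\[
u_{m,\theta}(n)=u^{\theta+m\cdot\alpha}(n-m).
\]
This is a normalized eigenfunction of $L_{V,\theta}$ with eigenvalue $E(\theta+m\cdot\alpha)$. We write $\mathbf 1_n$ for the standard basis of $\ell^2(\Z^d)$.

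\subsection{Completeness for almost every phase}
The next argument is from \cite{JK}; see also \cite{GY,CLSW}.

\begin{lemma}\label{ae}
There is a set $\Theta_0\subset\T\setminus\Lambda$ of full measure such that $\{u_{m,\theta}\}_{m\in\Z^d}$ is an orthonormal basis for each $\theta\in\Theta_0$.
\end{lemma}

\begin{proof}
Almost every $\theta$ satisfies $\|2\theta-k\cdot\alpha\|_\T\geq c_\theta(1+|k|)^{-d-1}$ for all $k$. For such $\theta$ all the $u_{m,\theta}$ exist, by \eqref{sigma}. Their eigenvalues are distinct because $\theta\notin\Lambda$, so they are orthogonal and $\sum_m|u_{m,\theta}(n)|^2\leq1$.

By Lemma~\ref{mult}, $|u^\theta(n)|^2$ is the mass at $E(\theta)$ of the spectral measure of $\mathbf 1_n$. The mass at $E$ is upper semicontinuous in $(\theta,E)$, so $|u^\theta(n)|^2$ is measurable in $\theta$. By translation invariance,
\[
\int_\T\sum_m|u_{m,\theta}(n)|^2\,d\theta=\int_\T\sum_m|u^\theta(n-m)|^2\,d\theta=1 .
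\]
So for almost every $\theta$ the sum equals one for all $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}(A)}
Fix $\delta_h(\theta)<\delta'<\delta''<1$ and $0<\epsilon<(1-\delta'')/8$. Choose $R$ such that
\[
\|2\theta-n\cdot\alpha\|_\T\geq e^{-\delta'h(n)}\geq2e^{-\delta''h(n)}\qquad\text{for }|n|\geq R .
\]
Let $\Theta$ be the set of $\theta'\in\Theta_0$ with $\|2\theta'-n\cdot\alpha\|_\T\geq e^{-\delta''h(n)}$ for all $|n|\geq R$. Constants may now depend on $h,\delta'',\epsilon,R$, but not on $\theta'\in\Theta$.

\medskip\noindent\textbf{Homogeneity.}
The condition with index $n$ removes a set of measure $2e^{-\delta''h(n)}$. This set meets $(\theta-r,\theta+r)$ only if $e^{-\delta'h(n)}\leq4r$. Therefore
\[
|(\theta-r,\theta+r)\setminus\Theta|\leq8r\sum_{n:\ e^{-\delta'h(n)}\leq4r}e^{-(\delta''-\delta')h(n)}=o(r),
\]
and $\theta$ is a limit of points $\theta_j\in\Theta$.

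\medskip\noindent\textbf{Uniformity.}
We claim that for $\theta'\in\Theta$,
\begin{equation}\label{tails}
|u_{m,\theta'}(n)|\leq C_me^{-(1-\delta''-2\epsilon)h(n)},\qquad |u_{m,\theta'}(n)|\leq C_ne^{-(1-\delta'')h(m)/8}.
\end{equation}
Let $n_i,\sigma_i$ belong to the phase $\theta'+m\cdot\alpha$, as in Theorem~\ref{eig}(B). For $|k|\leq|n_i|^{1/2}$ we have $h(k)\leq\epsilon h(n_i)+C$. So \eqref{bumps} and \eqref{sigma} give
\begin{gather}
|u_{m,\theta'}(n)|\leq C\sum_i\sigma_i\,e^{\epsilon h(n_i)-h(n-m+n_i)},\label{u1}\\
\sigma_i\leq Ce^{-h(n_i)+\delta''h(n_i-2m)}\quad\text{if }|n_i-2m|\geq R.\label{u2}
\end{gather}
Since also $\sigma_i\leq1$, we have $\sigma_i\leq C_me^{-(1-\delta'')h(n_i)}$ for all $i$. By subadditivity, the $i$-th term of \eqref{u1} is at most $C_me^{-(1-\delta''-2\epsilon)h(n)}e^{-\epsilon h(n_i)}$. The $n_i$ are distinct, so summation gives the first bound.

For the second bound we may take $|m|$ large. Put $x_i=h(n_i-m)$. We claim that
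\[
\sigma_i\leq Ce^{-(1-\delta'')h(m)/4+x_i/2}.
\]
This is clear if $x_i\geq h(m)/2$. Otherwise $h(n_i-2m)\geq h(m)/2$, so \eqref{u2} applies and gives $\sigma_i\leq Ce^{-(1-\delta'')h(m)+2x_i}$. The claim then follows from $\sigma_i\leq\sigma_i^{1/4}$. As $h(n_i)\leq h(m)+x_i$, the $i$-th term of \eqref{u1} is at most $C_ne^{-(1-\delta'')h(m)/8}e^{-x_i/4}$. Summation proves \eqref{tails}.

\medskip\noindent\textbf{Compactness.}
By the first bound in \eqref{tails}, we can pass to a subsequence along which $u_{m,\theta_j}\to u_m$ in $\ell^2$ for every $m$. Since $L_{V,\theta_j}\to L_{V,\theta}$ in norm, the $u_m$ are orthonormal eigenfunctions of $L_{V,\theta}$. The second bound and dominated convergence give $\sum_m|u_m(n)|^2=1$ for all $n$. Hence the $u_m$ form a basis.

By Lemma~\ref{mult}, every eigenfunction is a combination of at most two of them, so it is $O(e^{-(1-\delta''-2\epsilon)h(n)})$. Letting $\delta''\downarrow\delta_h(\theta)$ and $\epsilon\downarrow0$ completes the proof.\qed

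\section{Spectral gaps and singular continuous spectrum}

\subsection{Location of a resonant gap}\label{loc}
Fix $E\in[-3,3]$ and one of its sites $n=n_i$ with $|n|\geq R_0$, where $R_0=R_0(\kappa,\tau,d)>N_0$ is sufficiently large. Write $K=K_i$, so that $\frac12K^{2/3}\leq|n|\leq2K$. Put
\[
\psi=(B_i)_{11}+(B_i)_{21},\qquad g=\bar\psi^{\,2},\qquad q=\frac12\int_{\T^d}|\psi|^2\,dx .
\]
Since $|(B_i)_{11}|^2-|(B_i)_{21}|^2=1$, Theorem~\ref{structure}(C) gives
\begin{equation}\label{psi}
|\psi(x)|\geq\|B_i\|_{0,0}^{-1}\geq cK^{-3b},\qquad \|g\|_{h,0}\leq CK^{6b},\qquad K^{-7b}\leq q\leq K^{7b}.
\end{equation}
By \eqref{tame} we also have $\|g\|_{h,20a}\leq CK^{6b+10a}$. Hence
\begin{equation}\label{gtail}
|\widehat g(n)|\leq K^{-3a}e^{-h(n)},\qquad \sum_{|k|>K^{3/5}}|\widehat g(k)|\leq K^{-a}.
\end{equation}

\begin{lemma}\label{avg}
Let $W$ be real, and suppose $\|X_i\|+\|W\|_{0,\tau}\leq\zeta\leq K^{-99b}$. Set
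\[
\mu(W)=\mu_i+\frac12\int W|\psi|^2\,dx,\qquad \nu(W)=\nu_i+\frac i2\int Wg\,\ee(-n\cdot x)\,dx,
\]
and $\cR=K^{45b}\zeta\,(\zeta+K^{-a}e^{-h(n)})$. Then $\cR\leq K^{-50b}\zeta$, and the endpoints of $G_n(V+W)$ are
\[
E+q^{-1}\big(\mu(W)\pm|\nu(W)|+O(\cR)\big).
\]
\end{lemma}

\begin{proof}
We may assume $\zeta>0$, since the case $\zeta=0$ follows by taking a limit. For $Z=B_iQ_n$, direct multiplication gives
\[
\cG:=Z^{-1}\cN Z=\frac i2\begin{pmatrix}|\psi|^2&g\,\ee(-n\cdot x)\\-\bar g\,\ee(n\cdot x)&-|\psi|^2\end{pmatrix},\qquad \|\cG\|_{0,\tau}\leq K^{8b}.
\]
By Theorem~\ref{structure}(A),(B) and \eqref{munu}, $K_{i+1}^{-100a}\leq\eta_i^2\leq C\zeta^2$. Let $|y|\leq K^{14b}\zeta$ and $F=(W-y)\cG$. By \eqref{shear}, $Z$ conjugates $\cS_{E+y}^{V+W}$ to $\pm(e^{X_i}+O(\zeta^2))e^F$.

Solve $Y(x+\alpha)-Y(x)=F(x)-\int F$ with $\int Y=0$. By \eqref{DC}, both $F$ and $Y$ are $O(K^{22b}\zeta)$. After a further conjugation by $e^Y$, the cocycle is $\pm e^{\widetilde X(x)}$, where $\widetilde X(x)\in\mathrm{su}(1,1)$ and
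\[
\widetilde X(x)=X_i+\int F+O(K^{44b}\zeta^2)=X\big(\mu(W)-qy,\ \nu(W)\big)+O(K^{-b}\cR).
\]
The last step uses \eqref{gtail}.

The flow of $X(\mu,\nu)$ moves the direction with angle $\varphi$ at speed $\mu+\operatorname{Im}(\nu e^{-2i\varphi})$. Let $r(y)$ be the rotation number of $e^{\widetilde X}$, regarded as a small real number. Then $2\rho(\cS_{E+y}^{V+W})=n\cdot\alpha+2r(y)$ modulo $\Z$.

If $|\mu(W)-qy|>|\nu(W)|+\cR$, the speed is bounded away from zero, and $r(y)$ has the sign of $\mu(W)-qy$. By \eqref{psi}, this happens with opposite signs at $y=\pm K^{14b}\zeta$. If $|\mu(W)-qy|<|\nu(W)|-\cR$, there are two directions, independent of $x$, at which the speed has opposite signs for all $x$. Lifted orbits are then bounded, and $r(y)=0$. The lemma follows from the continuity and monotonicity of the rotation number in the energy.
\end{proof}

Take $|n|\geq R_0$ and $E\in G_n$. By Theorem~\ref{structure}, $n=n_i$ for some $i$, with $\eta_i=0$ and $|\mu_i|\leq|\nu_i|$. Lemma~\ref{avg} with $W=0$ and $\zeta=2|\nu_i|$ gives
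\begin{equation}\label{upper}
\frac{\|X_i\|}{2q}\leq|G_n|\leq\frac{3|\nu_i|}q\leq|n|^{-90a}e^{-h(n)}.
\end{equation}
This proves the first assertion of Theorem~\ref{main3}.

\subsection{Proof of Theorem~\ref{main2}}
(A) Let $\rho(E)\notin\Lambda$. By Lemma~\ref{mult} and Theorem~\ref{eig}, it suffices to show that \eqref{series} is equivalent to $\sum t_i^2<\infty$. Every term of \eqref{series} is finite, so only large $|n|$ matter.

If $n$ is not one of the $n_i$, then $\|2\rho(E)-n\cdot\alpha\|_\T>|n|^{-2a}$. H\"older continuity of $\rho$ gives $\dist(E,G_n)\geq c|n|^{-8a}$. By \eqref{upper}, these terms have a finite sum.

For $n=n_i$, let $\gamma_i\in[0,1)$ be the half-length of $G_n$ divided by the distance from $E$ to its midpoint. Apply Lemma~\ref{avg} with $W=0$ and $\zeta=2|\mu_i|$. Together with \eqref{munu}, it gives
\[
\gamma_i=\frac{|\nu_i|}{|\mu_i|}+O(K_i^{-50b})=\tanh2t_i+O(K_i^{-50b}).
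\]
Since $|G_n|/\dist(E,G_n)=2\gamma_i/(1-\gamma_i)$, the equivalence follows.

\medskip
(B) Fix $\theta$ and $n$, and let $r\to0$. For a small $c>0$, a union bound yields $\theta'\in\Theta_0$ with $|\theta'-\theta|<r$ and
\[
\|2\theta'-k\cdot\alpha\|_\T\geq cr(1+|k|)^{-d-1}\quad\text{for all }k .
\]
Apply \eqref{bumps} to $u_{m,\theta'}(n)$ with $|m|\geq6|n|+6$. The terms with $|n_i|\leq|m|/4$ contribute at most $C|m|^{d-20a}$. For the other terms, \eqref{sigma} gives $\sigma_i\leq Cr^{-1}|n_i|^{d+1-95a}$. Thus $|u_{m,\theta'}(n)|\leq Cr^{-1}|m|^{-19a}$. With $T=r^{-1/(4d)}$, Lemma~\ref{ae} gives
\[
\mathbf 1_n=\sum_{|m|\leq T}\overline{u_{m,\theta'}(n)}\,u_{m,\theta'}+o(1)\quad\text{in }\ell^2 .
\]
Let $I_r$ be the $r^{1/2}$-neighborhood of the eigenvalues in this sum, so that $|I_r|\leq Cr^{1/4}$. Let $\mathcal P_r$ be the spectral projection of $L_{V,\theta}$ onto $\R\setminus I_r$. Since $\|L_{V,\theta}-L_{V,\theta'}\|\leq4\pi r$, we have $\|\mathcal P_ru_{m,\theta'}\|\leq4\pi r^{1/2}$ for $|m|\leq T$. Hence $\|\mathcal P_r\mathbf 1_n\|\leq CT^dr^{1/2}+o(1)\to0$. As $|I_r|\to0$, the spectral measure of $\mathbf 1_n$ is singular.\qed

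\subsection{Proof of Theorem~\ref{main3}}
It remains to prove the lower bound. Fix $\epsilon>0$, let $|n|$ be large, and put
\[
\lambda_1=e^{-(1+\epsilon)h(n)},\qquad \lambda_2=e^{-(1+2\epsilon)h(n)},\qquad \mathcal B=\{V\in\Omega:|G_n(V)|\leq\lambda_2\}.
\]
The set $\mathcal B$ is Borel, because $|G_n(V)|$ is upper semicontinuous in $V$. Note that any fixed power of $|n|$ is $e^{o(h(n))}$.

Let $V\in\mathcal B$ and $E\in G_n(V)$, and use the notation of Section~\ref{loc}. By \eqref{upper}, $\|X_i\|\leq2K^{7b}\lambda_2$. By \eqref{psi}, $\sum_k|\widehat g(k)|\geq|g(0)|\geq cK^{-6b}$. So \eqref{gtail} provides a $k$ with
\[
|k|\leq K^{3/5}\leq(2|n|)^{9/10},\qquad |\widehat g(k)|\geq K^{-7b}.
\]
Let $W=2\operatorname{Re}\big(\xi\,\ee((n-k)\cdot x)\big)$, where $|\xi|\geq\lambda_1$ and $V+W\in\Omega$. Then $|\xi|\leq2f(n-k)\leq e^{-h(n)/2}$. By \eqref{gtail},
\[
|\nu(W)|=\Big|\nu_i+\frac i2\big(\xi\,\widehat g(k)+\bar\xi\,\widehat g(2n-k)\big)\Big|\geq\frac13K^{-7b}|\xi| .
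\]
Lemma~\ref{avg} applies with $\zeta=K^b|\xi|$, and then $\cR=o(K^{-7b}|\xi|)$. Therefore $|G_n(V+W)|\geq K^{-15b}|\xi|>\lambda_2$, that is, $V+W\notin\mathcal B$.

For $|k|\leq(2|n|)^{9/10}$, let $p_k(V)$ be the probability of $\mathcal B$ when the coefficients with indices $\pm(n-k)$ are resampled and the others are kept. We have shown that each $V\in\mathcal B$ satisfies, for some such $k$,
\[
p_k(V)\leq\Big(\frac{\lambda_1}{\varepsilon f(n-k)}\Big)^2\leq p_*:=e^{-\epsilon h(n)} .
\]
By Fubini's theorem, $\mathbb P(\mathcal B\cap\{p_k\leq p_*\})\leq p_*$ for each $k$. Hence $\mathbb P(\mathcal B)\leq C|n|^de^{-\epsilon h(n)}$, which is summable in $n$. Apply the Borel--Cantelli lemma, and let $\epsilon\to0$ along a sequence.\qed

\subsection{Proof of Theorem~\ref{main1}(B) and (C)}
Let $\delta_h(\theta)>1$, so that $\theta\notin\Lambda$. By Theorem~\ref{main2}(B), it suffices to exclude eigenvalues. Suppose $E$ is one. Constants may now depend on $V,h,\theta,E$.

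By Theorem~\ref{eig}, $\delta_h(\rho(E))>1$ and $\sum t_i^2<\infty$. By Theorem~\ref{structure}(A), there are $\epsilon>0$ and infinitely many sites $n=n_i$ with $\eta_i\leq e^{-(1+\epsilon)h(n)}$. Since the $t_i$ are bounded, \eqref{munu} gives
\begin{equation}\label{small}
\|X_i\|\leq Ce^{-(1+\epsilon)h(n)}
\end{equation}
at these sites. We let $|n|\to\infty$ along them.

\medskip\noindent\textbf{Typical hopping.}
Lemma~\ref{avg} with $W=0$ gives $|G_n|\leq CK^{7b}e^{-(1+\epsilon)h(n)}$. This is impossible for any $V$ that satisfies the limit relation in Theorem~\ref{main3}, which proves (B).

\medskip\noindent\textbf{Explicit hopping.}
Let $\beta<1$ and $\widehat V_k=\varepsilon f(k)$. Put
\[
W=-\sum_{|k|_*>|n|_*/2}\widehat V_k\,\ee(k\cdot x),\qquad h'(k)=(|n|_*/2)^{\beta-1}|k|_* .
\]
On the Fourier support of $V+W$ we have $h'\leq h$, so $\|V+W\|_{h',s_0}\leq\varepsilon_*$. Since $R_0$ does not depend on the length, \eqref{upper} gives
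\[
|G_n(V+W)|\leq e^{-h'(n)}=e^{-2^{1-\beta}h(n)} .
\]
Lemma~\ref{avg} applies with $\zeta=2e^{-2^{-\beta}h(n)}$, and yields $|\nu(W)|\leq CK^{45b}e^{-2^{1-\beta}h(n)}$. Combine this with \eqref{small} and $2^{1-\beta}>1$. For some $\epsilon'>0$ we get
\begin{equation}\label{contra}
|S_n|\leq e^{-\epsilon'h(n)},\qquad\text{where}\quad S_n=\sum_{|n-k|_*>|n|_*/2}\frac{f(n-k)}{f(n)}\,\widehat g(k).
\end{equation}

We now bound $S_n$ from below. Since $t_l\to0$, \eqref{lac} gives
\[
\|B_i\|_{0,0}\leq2\prod_{l<i}e^{t_l}\leq Ce^i\leq C\ln|n| .
\]
Hence $\sum_k|\widehat g(k)|\leq C\ln^2|n|$, and $|g(0)|\geq c\ln^{-2}|n|$ by \eqref{psi}.

For $k$ in the sum $S_n$, put $t=\min\{|k|_*/|n|_*,1/2\}$. Then $|n-k|_*\geq(1-t)|n|_*$. By the convexity of $t\mapsto1-(1-t)^\beta$, and since $2t\leq(2t)^\beta$,
\[
h(n)-h(n-k)\leq2t(1-2^{-\beta})h(n)\leq(2^\beta-1)h(k).
\]
So $f(n-k)/f(n)\leq Ce^{(2^\beta-1)h(k)}$. As $\|g\|_{h,0}\leq CK^{6b}$, the terms with $h(k)>\ln^2|n|$ contribute at most $CK^{6b}e^{-(2-2^\beta)\ln^2|n|}$, both to $S_n$ and to $g(0)=\sum_k\widehat g(k)$. All remaining $k$ occur in $S_n$ and satisfy
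\[
f(n-k)/f(n)=1+O(|n|^{\beta-1}\ln^{2/\beta}|n|).
\]
Therefore $S_n=g(0)+O(|n|^{-(1-\beta)/2})$, and $|S_n|\geq c\ln^{-2}|n|$. This contradicts \eqref{contra} and proves (C).\qed

\section{Almost reducibility without loss of weight}\label{KAM}

It remains to prove Theorem~\ref{structure}. In this section constants do not depend on $N_0$, and $N_0=N_0(\kappa,\tau,d)$ is taken large enough to absorb them. Put $\varepsilon_*=N_0^{-101a}$ and $N_j=N_0^{(3/2)^j}$ for $j\geq-1$.

Let $|F|_j$ be the norm $\|F\|_{h_j,0}$ for the length $h_j(k)=h(k)+N_j^{-1/2}|k|$. These norms decrease with $j$, and
\begin{equation}\label{cauchy}
\|F\|_{h,p}\leq CN_j^{p/2}|F|_j,\qquad 0\leq p\leq20a .
\end{equation}
Let $V_j$ be the truncation of $V$ to the modes $|k|\leq N_j^{1/2}$. Then
\begin{equation}\label{approx}
|V_0|_0\leq N_0^{-100a},\qquad |V_{j+1}-V_j|_{j+1}\leq N_j^{-200a},\qquad \|V-V_j\|_\infty\leq N_j^{-200a}.
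\end{equation}

\subsection{The iteration}

\begin{proposition}\label{iter}
Let $|E|\leq3$. For $j\geq0$ there are $\ell_j\in\Z^d$, $A^{(j)}\in\mathrm{SU}(1,1)$, $F_j:\T^d\to\mathrm{su}(1,1)$, and $B^{(j)}:\T^d\to\mathrm{SU}(1,1)$ homotopic to the identity, such that $B^{(j)}$ conjugates $\cS_E^{V_j}$ to $D_{\ell_j\cdot\alpha/2}(A^{(j)})^{[\ell_j]}e^{F_j}$, and
\[
|\ell_j|\leq2N_{j-1},\qquad |(A^{(j)})^{[\ell_j]}|_j\leq10,\qquad |B^{(j)}|_j\leq N_j^{2b},\qquad |F_j|_j\leq N_j^{-100a}.
\]
\end{proposition}

\begin{proof}
Start with $\ell_0=0$, $B^{(0)}=I$, $F_0=V_0\cN$ and $A^{(0)}=\cS_E^0=D_{1/4}(I-E\cN)$. The norm of $A^{(0)}$ is at most $4$. Given the data at stage $j$, write $N=N_j$ and $\phi_j=\rho(A^{(j)})$. We will use the identity
\[
D_{\ell\cdot\alpha/2}A^{[\ell]}(x)=Q_\ell(x+\alpha)AQ_\ell(x)^{-1}.
\]

\textbf{Step 1: Removing a resonance.} Call stage $j$ \emph{resonant} if
\[
\|2\phi_j-k_j\cdot\alpha\|_\T<N^{-a}\quad\text{for some }0<|k_j|\leq N .
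\]
In that case \eqref{DC} shows that $k_j$ is unique and that $\|2\phi_j\|_\T\geq\frac\kappa2N^{-\tau}$. Let $P,t$ be given by \eqref{diag} for $A^{(j)}$, and put $\widetilde P=P^{[\ell_j]}$. Then
\begin{equation}\label{Pnorm}
|\widetilde P|_j\leq1+e^{h_j(\ell_j)}\sinh2t\leq1+\frac{10}{|\sin2\pi\phi_j|}\leq\frac12N^b .
\end{equation}
The weight $e^{h_j(\ell_j)}$ causes no loss here, because it is already contained in the norm of $(A^{(j)})^{[\ell_j]}$. Set $\ell=\ell_j+k_j$ and $A=D_{\phi_j-k_j\cdot\alpha/2}$.

If the stage is not resonant, set $\widetilde P=I$, $\ell=\ell_j$ and $A=A^{(j)}$. In both cases, $B^{(j)}\widetilde P$ conjugates $\cS_E^{V_j}$ to $\mathcal Ae^{F'}$, where
\[
\mathcal A=D_{\ell\cdot\alpha/2}A^{[\ell]},\qquad F'=\widetilde P^{-1}F_j\widetilde P,\qquad |F'|_j\leq N^{2b-100a}.
\]

\textbf{Step 2: The cohomological equation.} Let $\Gamma$ be the truncation of $F'$ to the modes $|k|\leq N/2$. Expanding $Q_\ell^{-1}\Gamma Q_\ell$ in a Fourier series, we write
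\[
\Gamma=\sum_k\Gamma_k^{[\ell]}\,\ee(k\cdot x),\qquad \Gamma_k\in\mathrm{sl}(2,\mathbb C),\quad \Gamma_0\in\mathrm{su}(1,1).
\]
Here $|k|\leq N/2+|\ell|$. This is at most $N$ in the non-resonant case and at most $3N$ in the resonant case.

Let $\mathcal T$ be the map $Y\mapsto A^{-1}YA$ on $\mathrm{sl}(2,\mathbb C)$. For $Y_j=\sum_{k\neq0}y_k^{[\ell]}\ee(k\cdot x)$, the equation
\begin{equation}\label{cohom}
\mathcal A^{-1}Y_j(\cdot+\alpha)\mathcal A-Y_j=\Gamma-\Gamma_0^{[\ell]}
\end{equation}
is equivalent to $(\ee(k\cdot\alpha)\mathcal T-1)y_k=\Gamma_k$ for $k\neq0$.

The eigenvalues of $\mathcal T$ are $1$ and $\ee(\pm2\rho(A))$ if $A$ is elliptic, and they are positive otherwise. In the resonant case, $\|2\rho(A)\|_\T<N^{-a}$. So by \eqref{DC} and the definition of resonance, all eigenvalues of $\ee(k\cdot\alpha)\mathcal T-1$ have modulus at least $N^{-a}$ for the $k\neq0$ that occur. By the Cayley--Hamilton theorem, the inverse equals $\sum_{l=0}^2q_l(k)\mathcal T^l$, with scalars $|q_l(k)|\leq CN^{3a}$. Thus
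\[
Y_j=\sum_{l=0}^2(A^{[\ell]})^{-l}\Big(\sum_{k\neq0}q_l(k)\Gamma_k^{[\ell]}\ee(k\cdot x)\Big)(A^{[\ell]})^l
\]
solves \eqref{cohom}. By uniqueness it takes values in $\mathrm{su}(1,1)$. The inner sum is obtained by multiplying each Fourier coefficient of each entry of $\Gamma$ by a scalar of size at most $CN^{3a}$. Hence
\begin{equation}\label{Y}
|Y_j|_j\leq CN^{3a}|F'|_j\leq N^{-96a}.
\end{equation}

\textbf{Step 3: The new error.} Put $\ell_{j+1}=\ell$, $A^{(j+1)}=Ae^{\Gamma_0}$ and $B^{(j+1)}=B^{(j)}\widetilde Pe^{Y_j}$. Then $|\ell_{j+1}|\leq2N$ and $|B^{(j+1)}|_j\leq N^{3b}=N_{j+1}^{2b}$. Since $|\Gamma_0^{[\ell]}|_j\leq|F'|_j$,
\begin{equation}\label{incr}
|(A^{(j+1)}-A)^{[\ell]}|_j\leq N^{-96a}.
\end{equation}
The norm of the normal form starts at no more than $4$, is reset to $1$ at each resonance, and grows only by the summable amounts \eqref{incr}. So it stays below $10$.

By \eqref{cohom} and \eqref{shear}, the new error is defined by
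\[
e^{F_{j+1}}=e^{-\Gamma_0^{[\ell]}}\,e^{-Y_j-\Gamma+\Gamma_0^{[\ell]}}\,e^{F'}\,e^{Y_j}\exp\big((V_{j+1}-V_j)(B^{(j+1)})^{-1}\cN B^{(j+1)}\big).
\]
The first four exponents add up to $F'-\Gamma$, and $|F'-\Gamma|_{j+1}\leq e^{-\sqrt N/4}$. With \eqref{Y} and \eqref{approx}, we get
\[
|F_{j+1}|_{j+1}\leq C\big(e^{-\sqrt N/4}+N^{-192a}+N^{6b-200a}\big)\leq N^{-150a}=N_{j+1}^{-100a}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{structure}}
By \eqref{shear} and \eqref{approx}, $B^{(j)}Q_{\ell_j}$ conjugates $\cS_{E+y}^V$ to
\begin{equation}\label{full}
A^{(j)}+O\big(N_j^{-100a}+N_j^{4b}|y|\big).
\end{equation}
For $y=0$, \eqref{holder} gives
\begin{equation}\label{rot}
\|\rho(E)-\phi_j-\ell_j\cdot\alpha/2\|_\T\leq CN_j^{-50a}.
\end{equation}
For $N_{j+1}^{-3a}<|y|\leq N_j^{-3a}$ it gives $|\rho(E+y)-\rho(E)|\leq CN_j^{2b-3a/2}\leq|y|^{1/4}$. This proves the H\"older continuity.

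Let $j_1<j_2<\cdots$ be the resonant stages. Put $j_0=0$, and $j_{i+1}=\infty$ if there are exactly $i$ resonant stages. Define $K_i=N_{j_i}$ and $n_i=\ell_{j_i+1}$ for $i\geq1$.

\medskip\noindent\textbf{Proof of (A).}
The bounds $|n_i|\leq2K_i$, $\eta_i\leq2K_i^{-a}$ and $\eta_i\geq K_{i+1}^{-b}$ follow from Step 1 and \eqref{rot}. Also $n_1=k_{j_1}\neq0$. Next, $n_{i+1}\neq n_i$ and $\|(n_{i+1}-n_i)\cdot\alpha\|_\T\leq4K_i^{-a}$. So \eqref{DC} gives $|n_{i+1}-n_i|\geq K_i^{100}$, and hence $|n_{i+1}|\geq K_i^{99}$.

Let $|n_i|>N_0$. Then $j=j_i\geq1$, and we claim that $|k_j|>N_{j-1}$. If stage $j-1$ is resonant, this was just shown. If it is not, then $\ell_{j-1}=\ell_j$, and \eqref{rot} gives
\[
\|2\phi_{j-1}-k_j\cdot\alpha\|_\T\leq2N_j^{-a}+CN_{j-1}^{-50a}<N_{j-1}^{-a}.
\]
This again forces $|k_j|>N_{j-1}$. Therefore $2|n_i|\geq|n_i-n_{i-1}|>K_i^{2/3}$.

Finally, let $|n|>N_0$ and $\|2\rho(E)-n\cdot\alpha\|_\T\leq|n|^{-2a}$. Choose $j$ with $N_{j-1}<2|n|\leq N_j$. Then $|n-\ell_j|\leq N_j$, and by \eqref{rot},
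\[
\|2\phi_j-(n-\ell_j)\cdot\alpha\|_\T\leq CN_j^{-4a/3}<N_j^{-a}.
\]
So either $n=\ell_j$, or stage $j$ is resonant and $n=\ell_{j+1}$. In both cases $n$ is one of the $n_i$.

\medskip\noindent\textbf{Proof of (C).}
If $j_{i+1}<\infty$, put $A_i=A^{(j_{i+1})}$ and $B_i=B^{(j_{i+1})}$. The factor $\widetilde P$ used at stage $j_{i+1}$ is then $P_i^{[n_i]}$. By \eqref{Pnorm},
\[
|\Pi_{i-1}|_{j_i}\leq\prod_{l\leq i}K_l^b\leq K_i^{3b},
\]
and \eqref{cauchy} gives the stated bound on $\|\Pi_{i-1}\|_{h,p}$.

Define $U^{(0)}=I$ and
\[
U^{(j+1)}=U^{(j)}\,\Pi_{i-1}e^{Y_j}\Pi_{i-1}^{-1}\qquad\text{for }j_i\leq j<j_{i+1}.
\]
By induction, $B^{(j+1)}=U^{(j+1)}\Pi_{i-1}$ in this range. By \eqref{Y} and \eqref{cauchy},
\[
\|\Pi_{i-1}e^{Y_j}\Pi_{i-1}^{-1}-I\|_{h,20a}\leq CN_j^{10a+6b-96a}\leq N_j^{-80a}.
\]
So the $U^{(j)}$ have norm at most $2$ and converge to some $U=U^{(\infty)}$. Put $U_i=U^{(j_{i+1})}$. If $j_{i+1}=\infty$, put $B_i=U\Pi_{i-1}=\lim_jB^{(j)}$ and $A_i=\lim_jA^{(j)}$. The last limit exists by \eqref{incr}.

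\medskip\noindent\textbf{Proof of (B) and (D).}
The conjugation in (B) is \eqref{full} with $y=0$ and $j=j_{i+1}$, or its limit as $j\to\infty$. The comparison of $\|2\rho(A_i)\|_\T$ with $\eta_i$ follows from \eqref{rot} and $\eta_i\geq K_{i+1}^{-b}$.

For $i\geq1$, the matrix $A$ at stage $j_i$ is diagonal and within $CK_i^{-a}$ of $\pm I$. Summing \eqref{incr} over $j_i\leq j<j_{i+1}$ gives
\[
\|(A_i-A)^{[n_i]}\|_{h,0}\leq2K_i^{-96a}.
\]
In particular $|(A_i)_{12}|\leq2K_i^{-96a}e^{-h(n_i)}$. Since $|\nu_i|\leq2|(A_i)_{12}|$, the bounds on $\mu_i$ and $\nu_i$ follow.

Lastly, $U_i\Pi_i=B_iQ_{n_i}P_iQ_{n_i}^{-1}$. By (B) and \eqref{Pnorm}, it conjugates $\cS_E^V$ to $D_{\rho(A_i)+n_i\cdot\alpha/2}+O(K_{i+1}^{2b-100a})$. Now \eqref{rot} gives (D).\qed

\end{document}
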